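\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tl}{\tilde}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Universal breakdown of invariant circles]{Universal breakdown of invariant circles at arbitrary dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the breakdown of invariant circles of dissipative standard maps is typically governed by renormalization of critical circle maps, for every value of the Jacobian in $(0,1)$. Fix the Jacobian and a rotation number of bounded type. For an open, dense and prevalent set of forcing terms, every invariant graph with this rotation number in the two-parameter family is an attractor on which the dynamics is conjugate to a rotation. It is either smooth and normally hyperbolic, or it has a single cubic critical orbit and obeys the same scaling laws, in phase space and in the parameter, as the critical Arnold map.
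\end{abstract}

\maketitle

\section{Preliminaries}

\subsection{Introduction}
This paper is concerned with the way in which a quasi-periodic attractor of a dissipative system is destroyed. The basic model is the \emph{dissipative standard family}, which we write as
\begin{equation}\label{family}
F_{K,\mu}(x,y)=(\vp(x)-by,\;x),\qquad \vp(x)=(1+b)x+\mu+KV(x).
\end{equation}
Here $V$ is a function on $\TT=\RR/\ZZ$, and the map acts on the cylinder $\RR^2/(1,1)\ZZ$ with constant Jacobian $b\in(0,1)$. For $K=0$ it has an attracting circle on which it is a rigid rotation. Fix an irrational $\rho\in(0,1)$ and increase $K$, adjusting $\mu$ so that the rotation number stays equal to $\rho$. The circle remains smooth up to a threshold $K_c$. Feigenbaum, Kadanoff and Shenker \cite{FKS} and Ostlund, Rand, Sethna and Siggia \cite{ORSS} conjectured that the dynamics at the threshold is universal. Whatever the value of $b$, it should typically have the small-scale structure of the \emph{critical Arnold map}
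\[
A(x)=x+\omega_0-\frac1{2\pi}\sin 2\pi x,\qquad \rho(A)=\rho .
\]
For the golden mean this structure is described by two well-known constants: approximately $-1.2886$ in phase space and $-2.8336$ in the parameter.

The one-dimensional part of this picture was established by de Faria and de Melo \cite{dFdM}, Yampolsky \cite{Ya}, and Guarino and de Melo \cite{GdM}. In dimension two the known results are local. Rand \cite{Ra} studied annulus maps near the golden-mean fixed point of renormalization. Gaidashev and Yampolsky \cite{GY} proved hyperbolicity of periodic points of renormalization in a space of almost commuting pairs, extended the operator to small two-dimensional perturbations, and showed that maps in its local stable manifolds have critical circles as attractors. They were motivated by a question of Pujals about a family which, in suitable coordinates, is \eqref{family} with $V=-\frac{1}{2\pi}\sin 2\pi x$ and $b$ small. When $b$ is not small, one has KAM theory \cite{CCL} and results on the existence, regularity and destruction of invariant graphs \cite{HLW,KMW,ZZ}. To our knowledge, the nature of the threshold itself has been studied only numerically; see \cite{CC,CF}.

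The difficulty is that a diffeomorphism has no critical points. Their role is played by tangencies between the neutral and the contracting directions \cite{PR,CP}. Away from the perturbative regime, nothing obvious limits the number or the order of such tangencies. For infinitely renormalizable maps of the disk, Crovisier, Lyubich, Pujals and Yang \cite{CLPY} developed a non-perturbative theory under the \emph{hypothesis} that there is a single, regular, non-degenerate critical orbit. In our setting the corresponding property has to be proved.

We prove the conjecture for all $b\in(0,1)$, all $\rho$ of bounded type, and typical $V$. The precise statement is Theorem~\ref{main}. It provides an open, dense and prevalent set of $V\in C^r(\TT)$, $r\ge10$, for which every invariant graph with rotation number $\rho$ in the family \eqref{family} is an attractor carrying dynamics conjugate to a rotation, and is of one of two kinds. Either it is smooth and normally hyperbolic, or it is \emph{critical}. In the critical case the graph is not $C^1$, and its $n$-th return maps near a distinguished point are $C^{1+\alpha}$-conjugate to those of $A$, up to errors which are super-exponentially small in $n$. Moreover, the rotation number responds to a change of $\mu$ with the same exponent as in the Arnold family. The second case always occurs at $K_c$. Since the set of good $V$ is open and dense, it contains trigonometric polynomials arbitrarily close to the sine. We do not decide whether a prescribed $V$, such as the sine itself, is good for a given $b$, and we do not treat rotation numbers of unbounded type.

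The proof does not start from a renormalization fixed point. As in Aubry--Mather theory, we view the linearized dynamics on the graph as a non-negative discrete Schr\"odinger operator. Tangencies then become almost null vectors of this operator. In \S\ref{sec:crit} we show that typically all of them lie near one orbit. The argument is a two-point version of Wegner's estimate \cite{We}, combined with a Borel--Cantelli approach to prevalence in the spirit of Kaloshin and Hunt \cite{KH}. In \S\ref{sec:growth} we deduce that the derivative is regular away from this orbit; this is the analogue of the hypothesis of \cite{CLPY}. In \S\ref{sec:order} we show that the tangency is typically cubic and that this property is open. In \S\ref{sec:reduction} we run renormalization backwards to construct an almost commuting pair which shadows the two-dimensional map at all levels. One-dimensional rigidity then applies.

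\subsection{Critical circle maps and almost commuting pairs}
Throughout the paper $b\in(0,1)$, an integer $r\geq 10$, and $\rho\in(0,1)$ of bounded type are fixed, and $\chi=\log(1/b)$. The convergents of $\rho$ are $p_n/q_n$, so that $q_{n+2}=d_nq_{n+1}+q_n$ with bounded $d_n$. We put $A_n=A^{q_n}-p_n$. We use two results from the one-dimensional theory.

\begin{thm}[\cite{Sw,dFG}]\label{realbounds}
The map $A$ is conjugate to the rotation by a quasisymmetric, hence bi-H\"older, homeomorphism. Its Lyapunov exponent is zero.
\end{thm}

\begin{thm}[\cite{GdM}]\label{rigidity}
Two $C^3$ critical circle maps with a single cubic critical point and the same rotation number of bounded type are $C^{1+\alpha}$-conjugate, for a universal $\alpha>0$.
\end{thm}

Consider a pair of increasing $C^k$ maps $\eta$ on $[0,\xi(0)]$ and $\xi$ on $[\eta(0),0]$, with $\xi\circ\eta(0)\in(0,\xi(0))$, or the mirror image of such a pair. Suppose that the only critical point of each map is a cubic one at $0$. Following \cite{GY}, we call the pair \emph{almost commuting} if $\eta\circ\xi$ and $\xi\circ\eta$ have the same $k$-jet at $0$. Gluing the ends of $[\eta(0),\xi\circ\eta(0)]$ by means of $\xi$ then produces a $C^k$ critical circle map \cite[\S1.2, \S1.5]{GY}. Near its critical point the original coordinate is a chart. In this chart the first return maps are the successive pre-renormalizations of the pair.

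\subsection{Invariant graphs}
The orbits of $F=F_{K,\mu}$ are the solutions of $x_{n+1}+bx_{n-1}=\vp(x_n)$. An invariant graph has the form $\Gamma=\{(x,g^{-1}(x))\}$, where $g$ is the lift of a circle homeomorphism and
\begin{equation}\label{graph}
g+b\,g^{-1}=\vp .
\end{equation}
We identify $\Gamma$ with $\TT$ by the coordinate $x$, and write $x_n=g^n(x)$. We call $\Gamma$ a \emph{$\rho$-graph} if $g$ has rotation number $\rho$, and then denote by $\nu$ its unique invariant probability measure. Since $\rho$ is of bounded type,
\begin{equation}\label{count}
\text{an arc $J$ contains at most $C(T\nu(J)+1)$ of any $T$ consecutive points of an orbit.}
\end{equation}

Fix a bound for $\|\vp'\|_{C^{r-1}}$, and let $\cC$ be the set of pairs $(\vp,g)$ which obey it and define a $\rho$-graph. Both terms on the left of \eqref{graph} are increasing, so $g$ is uniformly bi-Lipschitz. Hence $\cC$ is relatively compact in $C^2\times C^0$, and its limit points again define $\rho$-graphs.

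Constants $C$ and functions $o(n)$ may change from line to line, but they are uniform over $\cC$. Given a large scale $N$, we call a quantity \emph{tame} if it is at most $e^{o(N)}$, and \emph{negligible} if it is at most $e^{-\kappa N}$ for some $\kappa>0$ independent of $N$. We often use the following interpolation inequality. If a function on an interval of length at least $e^{-o(N)}$ has tame $C^r$ norm and is bounded by $\delta\le1$, then its $j$-th derivative is bounded by $e^{o(N)}\delta^{1-j/r}$.

\begin{lem}\label{zero}
The Lyapunov exponents of $F$ with respect to $\nu$ are $0$ and $-\chi$. For $n>0$,
\[
\|DF^n|_\Gamma\|\le e^{o(n)},\qquad \Lip g^n\le e^{o(n)},\qquad \Lip g^{-n}\le b^{-n}e^{o(n)} .
\]
\end{lem}
\begin{proof}
The exponents add up to $-\chi$. If the larger one is not zero, then neither is zero, and we may use Lyapunov charts \cite{KM} along the orbit of a $\nu$-typical point $x$. Let $J_n$ be the largest arc of $\Gamma$ with left endpoint $x$ whose iterates up to time $n$ stay in the charts.

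If $\nu(J_n)\not\to0$, then $\bigcap J_n$ is an arc of positive measure in the local stable manifold. Its iterates shrink to points, which is impossible because $\nu$ has no atoms. If $\nu(J_n)\to0$, then for large $n$ the arc $F^n(J_n)$ reaches the boundary of the $n$-th chart. Indeed, an orbit can leave the charts only through an unstable side, and a point of such a side leaves at the next step. By recurrence, for infinitely many $n$ the chart has a definite size, and the arc of $\Gamma$ which joins $x_n$ to its boundary has a definite measure. This contradicts $\nu(F^nJ_n)=\nu(J_n)\to0$.

The first bound follows from the semi-uniform subadditive ergodic theorem \cite{SS}, applied on $\overline{\cC}\times\TT$. The other two follow from it, since $\Gamma$ is Lipschitz and $\|DF^{-n}\|=b^{-n}\|DF^n\|$ at corresponding points.
\end{proof}

In the same way, Theorem~\ref{realbounds} gives $\Lip A^n\le e^{o(n)}$. By cutting an orbit into blocks of a fixed large length, one sees that the first bound of Lemma~\ref{zero} persists for $n\le CN$ along all orbits which start within $e^{-o(N)}$ of $\Gamma$. It also survives a negligible change of $\vp$ in $C^r$. By the chain rule these iterates have tame $C^r$ norms, and their $3$-jets depend on the initial point and on $\vp\in C^r$ with tame Lipschitz constants.

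\begin{lem}\label{slow}
An arc of $\nu$-measure at least $1/n$ has length at least $e^{-o(n)}$. In particular, $\dist(x_n,x)\ge e^{-o(|n|)}$ for all $x\in\TT$ and $n\ne0$.
\end{lem}
\begin{proof}
The first $Cn$ iterates of such an arc cover the circle, and $\Lip g^k\le e^{o(n)}$ for $k\le Cn$. Each arc between $x$ and $x_n$ has measure at least $1/(C|n|)$.
\end{proof}

\subsection{Dependence of the graph on the map}
The next lemma gives almost Lipschitz dependence without any assumption of normal hyperbolicity.

\begin{lem}\label{depend}
Let $g,\tl g$ define invariant graphs for $\vp,\tl\vp$.
\begin{itemize}
\item[(a)] If $\vp\ge\tl\vp$, then $g-\tl g\ge\vp-\tl\vp$. In particular, if both are $\rho$-graphs, then $\vp-\tl\vp$ has a zero.
\item[(b)] If both pairs belong to $\cC$, then $\|g-\tl g\|_\infty\le C_\eps\|\vp-\tl\vp\|_\infty^{1-\eps}$ for every $\eps>0$.
\end{itemize}
\end{lem}
\begin{proof}
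Put $E=g^{-1}-\tl g^{-1}$, so that $\tl g-g=\tl\vp-\vp+bE$. The integrals of $E^+$ and of $(\tl g-g)^+$ over a period are equal, since they compute the area of the same region. If $\vp\ge\tl\vp$, it follows that $\int E^+\le b\int E^+$. Thus $E\le0$, which is the inequality in (a). An irrational rotation number increases strictly when the map does, and this gives the second assertion.

For (b), let $\delta=\|\vp-\tl\vp\|_\infty$ and $M=\|E\|_\infty$. After interchanging the two maps if necessary, $E\ge M/2$ on an interval $J_0=[X,X']$ of length $M/C$. Let $J_k=[\tl g^{-k}X,g^{-k}X']$, taken to be empty if the endpoints are in the wrong order. The same comparison of areas gives
\[
\int_{J_k}E^+\le\int_{J_{k+1}}(\tl g-g)^+\le\delta|J_{k+1}|+b\int_{J_{k+1}}E^+ .
\]
We have $|J_k|\le C$ because the rotation numbers agree, and $|J_k|\le b^{-k}e^{o(k)}M$ by Lemma~\ref{zero}. Therefore
\[
M^2\le C\delta\sum_{k\geq1}\min\big(b^k,e^{o(k)}M\big)\le C_\eps\,\delta M^{1-\eps}.
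\]
Since $\|g-\tl g\|_\infty\le CM$, this proves (b).
\end{proof}

\section{Critical points of an invariant graph}\label{sec:crit}

\subsection{Profiles and peaks}
The linearized equation along the orbit of $x\in\Gamma$ is $z_{n+1}+bz_{n-1}=\vp'(x_n)z_n$. The substitution $z_n=b^{n/2}u_n$ turns it into
\begin{equation}\label{schr}
u_{n+1}+u_{n-1}=v_nu_n,\qquad v_n=b^{-1/2}\vp'(x_n).
\end{equation}
A \emph{profile} at $x$ is a positive solution $(u_n)_{n\in\ZZ}$ of \eqref{schr}. We always write $a_n=\log u_n$. Positivity gives $|a_{n+1}-a_n|\le C$, and Lemma~\ref{zero} gives
\begin{equation}\label{slope}
|a_n-a_k|\le\chi|n-k|/2+o(|n-k|).
\end{equation}
For Lebesgue almost every $x$, the sequence $b^{-n/2}Dg^n(x)$ is a profile, which we call the \emph{tangent profile}. By compactness, every point has a profile. Consequently, for every finitely supported $\psi$,
\begin{equation}\label{positive}
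Q_x(\psi):=\sum_n(v_n\psi_n^2-2\psi_n\psi_{n+1})=\sum_nu_nu_{n+1}\Big(\frac{\psi_{n+1}}{u_{n+1}}-\frac{\psi_n}{u_n}\Big)^2\ge0 .
\end{equation}

For $s<t$, let $P_x(s,t)$ be the value $z_t$ of the solution with $z_s=0$, $z_{s+1}=1$. In terms of any profile,
\begin{equation}\label{dirichlet}
P_x(s,t)=b^{(t-s-1)/2}\,u_su_t\sum_{k=s}^{t-1}\frac1{u_ku_{k+1}} .
\end{equation}
Hence $P_x(s,t)$ changes by a bounded factor when $s$ or $t$ changes by one, and it is comparable to the norm of $DF^{t-s}$ at $x_s$. With $T=t-s$,
\begin{equation}\label{logP}
\log P_x(s,t)=-\chi T/2+a_s+a_t-2\min_{[s,t]}a+O(1+\log T).
\end{equation}

\begin{defn}
A time $t$ is a \emph{$D$-peak} of a profile if there are $t_-<t<t_+$ such that $a\le a_t$ on $[t_-,t_+]$ and $a_{t_\pm}\le a_t-D$. If $t_\pm$ are the nearest such times, the open interval $W=(t_-,t_+)$ is the \emph{window} of the peak. We denote by $Z_D$ the set of points $x\in\Gamma$ which have a profile with a $D$-peak at time $0$. A \emph{critical point} of $\Gamma$ is a point of $\bigcap_{D}Z_D$.
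\end{defn}

A window may be much longer than $D$. The dynamics in a long window is contracting, however, and this keeps it under control.

\begin{lem}\label{window}
Let $W$ be the window of a $D$-peak at $x$.
\begin{itemize}
\item[(a)] The points $x_n$, $n\in W$, are $e^{-o(D)}$-separated in $\TT$. Thus $|W|\le e^{o(D)}$.
\item[(b)] Let $(\tl\vp,\tl g)\in\cC$, and suppose that $\delta=\|\vp-\tl\vp\|_\infty$ is negligible at scale $D$. Then, for fixed $\eps\in(0,1/2)$, some orbit of $\tl g$ satisfies $|\tl x_n-x_n|\le e^{o(D)}\delta^{1-\eps}$ for all $n\in W$.
\end{itemize}
\end{lem}
\begin{proof}
Let $s<t$ lie in the closure of $W$. By \eqref{dirichlet}, the norm of $DF^{t-s}$ at $x_s$ is at most $C(t-s)e^{2D}b^{(t-s)/2}$. This is less than $b^{(t-s)/4}\leq e^{-D}$ when $t-s\ge C_1D$, where $C_1$ is a large constant. For $t-s\le C_1D$ the norm is at most $e^{o(D)}$. So for each $t$ the sum of these norms over $s$ is tame at scale $D$.

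By variation of constants and induction on time, a pseudo-orbit of $F$ whose initial error and one-step errors are at most $\lambda$ stays within $e^{o(D)}\lambda$ of $(x_n)$ until the end of the window, provided $\lambda\leq e^{-o(D)}$ is small enough to absorb the quadratic terms. Taking $\tl x_{t_-}=x_{t_-}$ and using Lemma~\ref{depend}(b), we obtain (b).

For $t-s\le C_1D$, assertion (a) follows from Lemma~\ref{slow}. For $t-s\ge C_1D$, the same formula shows that $g^{t-s}$ maps the $\lambda$-neighborhood of $x_s$ into the neighborhood of $x_t$ of radius $Ce^{-D}\lambda+e^{o(D)}\lambda^2$. For a suitable $\lambda=e^{-o(D)}$ this radius is at most $\lambda/2$. If $\dist(x_s,x_t)\le\lambda/2$, then $g$ has a periodic point, which is impossible.
\end{proof}

Since the windows of a given depth have bounded length, the condition $x\in Z_D$ is closed in $(\vp,g,x)$. Therefore either $Z_D$ is empty for some $D$, or $\Gamma$ has a critical point. A critical point has a profile for which $0$ is a $D$-peak for all $D$.

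\begin{lem}\label{drop}
If $x\in Z_D$, then $\log P_x(-N,N)\le-\min(D,\chi N/2)+o(N)$. A $\rho$-graph of class $C^1$ has no critical points.
\end{lem}
\begin{proof}
By symmetry, assume that the minimum of $a$ on $[-N,N]$ is attained at $t\ge0$. By \eqref{slope}, $(a_0-a_t)+(a_N-a_t)\le\chi N/2+o(N)$. According to whether the window extends beyond $-N$ or not, $a_{-N}-a_0$ is at most $0$ or at most $\chi N/2-D+o(N)$. Now apply \eqref{logP}.

If $\Gamma$ is $C^1$, then $\frac1n\log Dg^n\to0$ uniformly, by unique ergodicity and because $\int Dg^n=1$. Inserting the tangent profile in \eqref{logP} gives $\log P_x(-N,N)=o(N)$ for every $x$.
\end{proof}

\subsection{Uniqueness of the critical orbit}
Given a critical point $c$, put $\ell(x)=-\log\dist(x,c)$.

\begin{defn}
The point $c$ is \emph{$m$-isolated up to depth $D_1\geq m$} if for every $D\in[m,D_1]$ and $x\in Z_D$ there is $|k|\le m$ with $\ell(x_k)\ge D/m$. It is \emph{$m$-isolated} if this holds for all $D_1$.
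\end{defn}

In the latter case every critical point lies on the orbit of $c$.

Choose smooth functions $B_1,B_2,B_3$ supported in $[-5,5]$, with $B_l(x)=x^l$ on $[-2,2]$ and $|B_1'|\le1$. For $V\in C^r(\TT)$, put
\begin{equation}\label{random}
V_\omega(x)=V(x)+\sum_{j\ge4}\ \sum_{i\in\ZZ}\ \sum_{l=1}^3\omega_{jil}\,2^{-j(r+1)}B_l(2^jx-i).
\end{equation}
The coefficients are $2^j$-periodic in $i$, and otherwise independent and uniformly distributed in $[-1,1]$. The law of $V_\omega-V$ is a compactly supported measure on $C^r(\TT)$. A Borel set which contains $V_\omega$ almost surely, for every $V$, is \emph{prevalent} in the sense of \cite{HSY}, and in particular dense. The events considered below are projections of Borel sets, and so are measurable.

\begin{thm}\label{unique}
For every $V$ and almost every $\omega$, the following holds in the family \eqref{family} with forcing term $V_\omega$. For all $K>0$, every critical point of a $\rho$-graph is $m$-isolated for some $m$.
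\end{thm}

It suffices to treat $K$ in a compact interval $[K_0,K_1]\subset(0,\infty)$. All the graphs which occur then belong to one class $\cC$. We begin with an elementary inequality, which will be used twice.

\begin{lem}\label{absorb}
Fix $\kappa>0$ and $\eps=1/(100r)$. Let $\eta=e^{-\kappa N}$, and let $w=2^{-j}$ satisfy $w\le\eta^{1/(10r)}<2w$. If $0\le\sigma\le e^{o(N)}(\eta+w\sigma)^{1-\eps}$ and $N$ is large, then $\sigma\le\eta^{0.9}$, and so $\sigma/w^r\le C\eta^{0.8}$.
\end{lem}
\begin{proof}
This is clear if $w\sigma\le\eta$. Otherwise $\sigma>\eta$, and the hypothesis gives $1\le e^{o(N)}w^{1-\eps}\eta^{-\eps}$, which is false for large $N$.
\end{proof}

\begin{prop}\label{twopoint}
Let $w$ be as in Lemma~\ref{absorb} with $\eta=e^{-D}$. Almost surely, the following holds for all large integers $D$ and all $K\in[K_0,K_1]$. Let $x,x'\in Z_D$, and let $u'$ be a profile at $x'$ with $u_0'=1$ and with a $D$-peak at $0$, whose window is $W'$. Then there is $n\in W'$ such that $u_n'\ge1/2$ and $\dist(x,x_n')\le6w$.
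\end{prop}
\begin{proof}
Call $\omega$ \emph{bad} if the assertion fails at depth $D$ for some $K,x,x',u'$. Record an interval of length $\eta$ containing $K$, and indices $i,i'$ such that $x$ and $x'$ are within $w$ of $iw$ and $i'w$. There are at most $C\eta^{-1}w^{-2}$ records. Note that $i\ne i'$, since $n=0$ does not satisfy the assertion.

Let $\omega,\tl\omega$ be bad with the same record, and suppose they differ only in the coefficients with indices $(j,i,1)$ and $(j,i',1)$. Write $\sigma_1,\sigma_2$ for the two differences multiplied by $Kw^r$, and $\sigma=\max|\sigma_k|$. Near the two bumps,
\[
\tl\vp'-\vp'=\sigma_1B_1'(\cdot/w-i)+\sigma_2B_1'(\cdot/w-i')+O(\eta),
\]
and elsewhere the difference is $O(\eta)$. By Lemma~\ref{depend}(a), $\|\tl\vp-\vp\|_\infty\le C(\eta+w\sigma)$.

Let $u$ be a profile at $x$ with $u_0=1$ and a $D$-peak at $0$. Let $\psi$ be equal to $u$ on the window $W$, and to zero elsewhere. Then
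\[
Q_x(\psi)=u_{t_-}u_{t_-+1}+u_{t_+}u_{t_+-1}\le Ce^{-2D}.
\]
Apply \eqref{positive} to $\psi$ along the orbit of $\tl g$ given by Lemma~\ref{window}(b), and subtract. Since $\sum\psi_n^2\le e^{o(D)}$, we get
\[
\sum_{n\in W}u_n^2\big(\sigma_1B_1'(x_n/w-i)+\sigma_2B_1'(x_n/w-i')\big)\ge-E,\qquad E=e^{o(D)}(\eta+w\sigma)^{1-\eps},
\]
where the bumps are understood periodically. By Lemma~\ref{window}(a), each bump contains at most one of the points $x_n$. The first bump contains $x$, so the inequality reads $\sigma_1+\theta\sigma_2\ge-E$ with $|\theta|\le1$.

The same argument for $x'$ gives $\theta'\sigma_1+\sigma_2\ge-E$. Here $|\theta'|\le1/4$, because $\omega$ is bad and the first bump lies within $6w$ of $x$. Interchanging $\omega$ and $\tl\omega$ gives two inequalities of the same form for $-\sigma_1,-\sigma_2$. Altogether,
\[
|\sigma_1|\le|\sigma_2|+E,\qquad|\sigma_2|\le|\sigma_1|/4+E,
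\]
so $\sigma\le3E$. By Lemma~\ref{absorb}, the two coefficients of $\omega$ and $\tl\omega$ differ by at most $C\eta^{0.8}$.

By Fubini's theorem, each record has probability at most $C\eta^{1.6}$. So the probability that $\omega$ is bad is at most $C\eta^{0.6}w^{-2}\le Ce^{-D/2}$, and the Borel--Cantelli lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unique}]
Let $c$ be a critical point, and let $u\le u_0=1$ be a profile for which $0$ is a $D$-peak for all $D$. We claim that $S=\{n:u_n\ge1/2\}$ is finite.

Suppose that $S$ contains arbitrarily large $n_1>0$; negative times are treated in the same way. Let $e^{-D'}$ be the minimum of $u$ on $[0,n_1]$, attained at $t_1$. Then $D'\to\infty$ as $n_1\to\infty$. Let $t_2$ be the first time after $n_1$ with $u_{t_2}\le e^{-D'}$, and let $t$ maximize $u$ on $[t_1,t_2]$. Then $t$ is a $D$-peak with $D=\lfloor D'-1\rfloor$. Proposition~\ref{twopoint}, applied to $x=c_t$ and $x'=c$, gives a time $n<t_1$ in the window of depth $D$ at $c$ with $\dist(c_t,c_n)\le6w$. Both $n$ and $t$ lie in the window of depth $D'+1$ at $c$. This contradicts Lemma~\ref{window}(a).

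Thus $S$ is finite. For large $D$, Proposition~\ref{twopoint} now places $Z_D$ within $Ce^{-D/(10r)}$ of $\{c_n:n\in S\}$. Since $g$ is bi-Lipschitz, $c$ is $m$-isolated for large $m$.
\end{proof}

\section{Regularity away from the critical point}\label{sec:growth}

Put $\Lambda_x(s,t)=\max_{s<k<t}\ell(x_k)$. The goal of this section is to show that the derivative of $F^n$ can be exponentially small only because of a close visit to $c$. From now on, constants may also depend on $m$.

\begin{thm}\label{growth}
Let $c$ be $m$-isolated up to depth $D_1$. If $\Lambda=\Lambda_x(s,t)<D_1/m$, then
\[
\log P_x(s,t)\ge-C\Lambda-o(t-s).
\]
If $\Gamma$ has no critical points, then $\log P_x(s,t)\ge-o(t-s)$, with $o(\cdot)$ depending on $\Gamma$.
\end{thm}

\subsection{Two ergodic lemmas}

\begin{lem}\label{variation}
For each $N$, every profile satisfies $\sum_{k=0}^{T-N}|a_{k+N}-a_k|\ge\chi NT/2-o_N(T)$.
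\end{lem}
\begin{proof}
The shift acts continuously on the compact space of all $(\vp,g,x,u)$ with $(\vp,g)\in\overline\cC$ and $u_0=1$. For an ergodic measure, the mean of $a_1-a_0$ is a Lyapunov exponent of \eqref{schr}. By Lemma~\ref{zero} it equals $\pm\chi/2$. Hence $|a_N-a_0|$ has mean at least $\chi N/2$ for every invariant measure. The assertion follows by passing to limits of empirical measures.
\end{proof}

\begin{lem}\label{badset}
For a critical point $c$, let $\cB_M=\bigcup_{i\in\ZZ}g^i\{\ell\ge\max(M,|i|)/m\}$. Then $\nu(\cB_M)\to0$ as $M\to\infty$, uniformly over $\cC$ and $c$.
\end{lem}
\begin{proof}
Given $\eps>0$, choose $M_0$ with $\|DF^{M_0}|_\Gamma\|\le e^{\eps M_0}$. For $\nu$-almost every $y$, let $\mathbf e(y)$ be a unit vector in the Oseledets direction with exponent $0$, and put
\[
Y(y)=\eps-M_0^{-1}\log\|DF^{M_0}\mathbf e(y)\| .
\]
Then $Y\ge0$ and $\int Y\,d\nu=\eps$.

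Let $y\in\cB_M$, so that $\ell(y_{-i})\ge L=\max(M,|i|)/m$ for some $i$. Put $n=\lfloor L/C_1\rfloor$, where $C_1$ is a large constant. By Lemma~\ref{drop}, the norm of $DF^{2n}$ at $c_{-n}$ is at most $b^{n/2}e^{o(n)}$. Since $g$ is bi-Lipschitz, the matrix $DF^{2n}$ at $y_{-i-n}$ differs from that one by at most $C^ne^{-C_1n}\le b^n$. For large $M$ its norm is therefore at most $b^{n/3}$, and
\[
\sum_{|k+i|\le n}Y(y_k)\ge\chi n/3-CM_0\ge\chi n/4 .
\]
As $|i|\le Cn$, the two-sided maximal function of $Y$ at $y$ is at least $1/C$. The maximal ergodic inequality gives $\nu(\cB_M)\le C\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{growth}}
Let $[s,t]=[0,T]$ and take any profile. Fix $\eps>0$, take $M$ large with $\nu(\cB_M)\le\eps$, and take $N\ge M/\eps$. By Lemma~\ref{variation}, there is an arithmetic progression of \emph{sample times} in $[0,T]$, with step $N$, along which $a$ has total variation at least $\chi T/2-o_N(T)$. This variation is the integral over $y\in\RR$ of the number of times the sampled sequence crosses the level $y$.

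A \emph{hill} at level $y$ is a maximal run of times in $[0,T]$ on which $a>y$. Its \emph{top} is the first time at which $a$ attains its maximum on the run, and its \emph{height} is that maximum minus $y$. A hill is \emph{inner} if it contains neither $0$ nor $T$. A hill containing a sample time accounts for at most two crossings. If it contains $0$ or $T$, it accounts for at most one, and only when $y\ge\min a$. Therefore
\begin{equation}\label{hills}
\chi T/2-o_N(T)\le a_0+a_T-2\min_{[0,T]}a+2\int n(y)\,dy,
\end{equation}
where $n(y)$ is the number of inner hills at level $y$ which contain a sample time.

If such a hill has height at most $M$, then $y$ lies at most $M$ below the value of $a$ at that sample time. These hills contribute at most $M(T/N+1)\le\eps T+M$ to the integral. The top of an inner hill of height $H$ is an $H$-peak. So if $\Gamma$ has no critical points and $M$ is large, there are no other inner hills.

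Otherwise, consider an inner hill with top $\tau$ and height $H>M$. The time $\tau$ is at distance at least $H/C>m$ from $0$ and $T$. By isolation, there is $k\in(0,T)$ with $|k-\tau|\le m$ and $\ell(x_k)\ge\min(H,D_1)/m$. Since $\Lambda<D_1/m$, we get $H\le m\ell(x_k)$. Let
\[
B=\bigcup\big\{[k-m\ell(x_k),\,k+m\ell(x_k)]:\ 0<k<T,\ \ell(x_k)\ge M/m\big\}.
\]
Then $\tau$ lies in a component $B'$ of $B$ with $|B'|\ge H$.

Fix $B'$. At each level, the number of hills with top in $B'$ exceeds the number of crossings of that level by $a|_{B'}$ by at most one. The levels which occur lie in an interval of length $C|B'|$, and the variation of $a$ on $B'$ is at most $C|B'|$. Thus the hills of height greater than $M$ contribute at most $C|B|$ in total.

Finally, $B\subset[-m\Lambda,T+m\Lambda]$. If $j\in B$, then $x_j$ lies in the union of those arcs in the definition of $\cB_M$ for which $|i|\le m\Lambda$. This union has at most $2m\Lambda+1$ components, and its measure is at most $\eps$. By \eqref{count}, $|B|\le C(\eps T+\Lambda+1)$. Combining this with \eqref{hills} and \eqref{logP}, we obtain
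\[
\log P_x(0,T)\ge-C\Lambda-C\eps T-o_N(T).
\]
The constant $C$ does not depend on $\eps$, which was arbitrary. \qed

\subsection{Smooth approximation of the dynamics on the graph}
In this subsection $c$ is $m$-isolated up to depth $D_1$. We first show that arcs which avoid $c$ are not strongly contracted.

\begin{lem}\label{arcs}
Let $J$ be an arc with $\Lambda_y(0,N)\le\Lambda$ for all $y\in J$. Suppose that $D=m\Lambda+m\log(1/|J|)+C_1\le D_1$, where $C_1$ is a large constant. Then $|g^N(J)|\ge|J|^Ce^{-C\Lambda-o(N)}$.
\end{lem}
\begin{proof}
Use the tangent profile at $y\in J$, and let its minimum on $[0,N]$ be attained at $t_*$. By Theorem~\ref{growth} and \eqref{logP},
\[
\log Dg^N(y)=a_N-a_0-\chi N/2\ge-2(a_0-a_{t_*})-C\Lambda-o(N).
\]
It is enough to show that $a_0-a_{t_*}<D$ on at least half of $J$.

Since $\int Dg^{-k}=1$, we have $a_{-k}\to-\infty$ as $k\to+\infty$ for almost every $y$. Let $t$ maximize $a$ on $(-\infty,t_*]$. If $a_0-a_{t_*}\ge D$, then $t$ is a $D$-peak. So there is $k$ with $|k-t|\le m$ and $\ell(y_k)\ge D/m>\Lambda$. As $t_*-t\ge D/C>m$, we have $k<N$. Hence $k\le0$ and $t\le m$. Moreover $y_t\in Z_D$, and $Dg^t(y)\ge b^{t/2}$ because $a_t\ge a_0$. The set of such $y$ has Lebesgue measure at most
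\[
\sum_{t\le m}b^{-t/2}|Z_D|\le Ce^{-D/m}\le|J|/2. \qedhere
\]
\end{proof}

At scale $N$, we call a time interval $(s,t)$ \emph{regular} for $x$ if $\Lambda_x(s,t)$ is bounded by a fixed function $o(N)$. Subsequent terms $o(N)$ depend on this function. By Lemma~\ref{slow}, the intervals $(-CN,0)$ and $(0,CN)$ are regular for $c$. For any $x$, at least one of $(0,N)$ and $(N,2N)$ is regular.

For $x\in\Gamma$, let $X_k(\xi,\xi')$ be the $k$-th term of the orbit of $F$ whose terms with indices $-N+1$ and $-N$ are $\xi$ and $\xi'$. On $\Gamma$ we have $\partial_\xi X_k=P(-N,k)>0$. Hence a function $h^{N,n}_x$ is defined near $x$ by
\begin{equation}\label{defh}
h_x^{N,n}\big(X_0(\xi,x_{-N})\big)=X_n(\xi,x_{-N}).
\end{equation}

\begin{prop}\label{smooth}
Let $N\le CD_1$ be large, let $0\le n\le CN$, and let $(-N,0)$ be regular for $x$. There is an interval $J$ centered at $x$, of length $e^{-o(N)}$, on which $h=h_x^{N,n}$ has tame $C^r$ norm. For $y\in J$ the interval $(-N,0)$ is regular, $|\log P_y(-N,0)|\le o(N)$, and
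\begin{equation}\label{approx}
|g^n(y)-h(y)|+\Big|\frac{P_y(-N,n)}{P_y(-N,0)}-h'(y)\Big|\le b^Ne^{o(N)} .
\end{equation}
Moreover, $F^N$ maps the ball of radius $e^{-o(N)}$ about the point $x_{-N}$ of $\Gamma$ into the $b^Ne^{o(N)}$-neighborhood of $\Gamma$.
\end{prop}
\begin{proof}
By Theorem~\ref{growth}, $\partial_\xi X_0\ge e^{-o(N)}$ at $(x_{-N+1},x_{-N})$. So $(X_0,\xi')$ is a system of coordinates, with tame $C^r$ bounds in both directions, on a neighborhood $U$ of this point. We take $U$ to be a square of size $e^{-o(N)}$ in these coordinates, so small that the orbits starting in $U$ stay regular. The Jacobian of $(\xi,\xi')\mapsto(X_0,X_{-1})$ is $b^{N-1}$. Therefore, in the new coordinates,
\[
|\partial X_{-1}/\partial\xi'|=b^{N-1}/\partial_\xi X_0 .
\]
It follows that $X_{-1}$ and its derivative with respect to $X_0$ differ by at most $b^Ne^{o(N)}$ from their values on the line $\xi'=x_{-N}$. The same is then true of $X_n$, which is a tame function of $(X_0,X_{-1})$. Its derivative with respect to $X_0$ is $\partial_\xi X_n/\partial_\xi X_0$.

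This proves \eqref{approx} for each $y$ whose backward orbit passes through $U$. By Lemma~\ref{arcs}, applied to the two arcs of $\Gamma\cap U$ adjacent to $x_{-N}$, such points $y$ fill an interval $J$ of the required size. Finally, over $J$ both $\Gamma$ and the image of $U$ are $b^Ne^{o(N)}$-close to the image of the line $\xi'=x_{-N}$. This gives the last assertion.
\end{proof}

\section{The order of the critical point}\label{sec:order}

For a critical point $c$, put
\[
\beta_N=\tfrac16\big(h_c^{N,N}\big)'''(c).
\]
For fixed $N$, this depends continuously on $(\vp,g,c)\in C^r\times C^0\times\TT$. We say that $c$ is \emph{non-degenerate} if it is $m$-isolated for some $m$ and $\beta_N\ge e^{-o(N)}$. This is the sense in which the critical orbit is unique and cubic. We will prove:

\begin{thm}\label{generic}
Let $\cG$ be the set of non-constant $V\in C^r(\TT)$ such that, for all $K\ge0$, every critical point of a $\rho$-graph of $F_{K,\mu}$ is non-degenerate. Then $\cG$ is open and prevalent.
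\end{thm}

\subsection{The local form of the iterates}
Let $c$ be $m$-isolated up to depth $D_1$, let $N\le CD_1$, and write $h=h_c^{N,N}$. By Lemma~\ref{drop} and \eqref{approx}, $|h'(c)|\le b^{N/2}e^{o(N)}$. Since $P>0$, we also have $h'\ge-b^Ne^{o(N)}$ on $J$. Evaluating at $c\pm b^{N/4}$ gives $|h''(c)|\le b^{N/4}e^{o(N)}$. Thus on $J$,
\begin{equation}\label{cubic}
\big|h'(x)-3\beta_N(x-c)^2\big|\le e^{o(N)}\big(|x-c|^3+b^{N/4}\big).
\end{equation}
Evaluating at $c+b^{N/12}$ shows that $\beta_N\ge-b^{N/12}e^{o(N)}$.

\begin{prop}\label{jets}
For every $V$ and almost every $\omega$, the following holds in the family with forcing term $V_\omega$. For all $K>0$ and all $m$, every $m$-isolated critical point of a $\rho$-graph satisfies $\beta_N\ge e^{-o(N)}$.
\end{prop}

The proof follows the scheme of Proposition~\ref{twopoint}, with a computation of $3$-jets in place of the quadratic form. It is given in Appendix~\ref{app}.

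\subsection{Persistence of non-degeneracy}
We next show that non-degeneracy can be recognized at a single scale.

\begin{prop}\label{persist}
For each $m\ge5$ there is $N_0$ with the following property. Suppose that for some $N\ge N_0$ a critical point $c$ is $m$-isolated up to depth $\chi N/4$, and $\beta_N\ge b^{N/(20m)}$. Then $c$ is non-degenerate.
\end{prop}
\begin{proof}
We show that the hypothesis for $N$ implies the hypothesis for $2N$.

Let $x\in Z_D$ with $\chi N/4\le D\le\chi N/2$. For some $|k|\le m$, the point $y=x_k$ satisfies $\sigma:=\dist(y,c)\le b^{N/(4m)}$. By Lemma~\ref{drop}, $P_y(-N,N)\le b^{N/4}e^{o(N)}$. So \eqref{approx} and \eqref{cubic} give
\[
\beta_N\sigma^2\le e^{o(N)}\big(\sigma^3+b^{N/4}\big).
\]
The term $e^{o(N)}\sigma^3$ can be absorbed into the left side. Hence $\sigma\le b^{N/10}\le e^{-D/m}$. Thus $c$ is $m$-isolated up to depth $\chi N/2$.

Now let $N\le n\le2N$, and put $\hat h=h_{c_N}^{N,n-N}$. By Theorem~\ref{growth},
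\[
\hat h'(c_N)=P_c(0,n)/P_c(0,N)\ge e^{-o(N)} .
\]
Both $h_c^{n,n}$ and $\hat h\circ h_c^{N,N}$ are within $b^Ne^{o(N)}$ of $g^n$ near $c$. By interpolation, their third derivatives at $c$ differ by at most $b^{N/2}$. The chain rule and the bounds on $h'(c)$ and $h''(c)$ give
\[
\beta_n=\hat h'(c_N)\beta_N+O(b^{N/2}),\qquad\text{so}\qquad\beta_n\ge e^{-o(N)}\beta_N .
\]
In particular $\beta_{2N}\ge b^{2N/(20m)}$. By induction $c$ is $m$-isolated. Summing the losses over the scales $2^jN$ shows that $\beta_n\ge e^{-o(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
For $K=0$ the graph is a straight line and has no critical points. Hence $V_\omega\in\cG$ almost surely, by Theorem~\ref{unique} and Proposition~\ref{jets}.

Suppose that $V_i\to V\in\cG$, and that for some $K_i$ there is a degenerate critical point $c^i$. By \eqref{graph}, $\vp$ is increasing whenever an invariant graph exists. As $V$ is not constant, the $K_i$ are bounded. After passing to a subsequence, the maps, the graphs and the points $c^i$ converge. The limit $c$ is a critical point, so it is non-degenerate, say with constant $m$.

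Put $m'=2m+5$, and fix $N\ge N_0(m')$ with $\beta_N>b^{N/(20m')}$. For large $i$ the same inequality holds at $c^i$, by continuity. Since the condition $x\in Z_D$ is closed, $c^i$ is also $m'$-isolated up to depth $\chi N/4$ for large $i$. By Proposition~\ref{persist}, $c^i$ is non-degenerate, a contradiction.
\end{proof}

\section{Reduction to an almost commuting pair}\label{sec:reduction}

Put $G_n=g^{q_n}-p_n$, and let $I_n$ be the interval with endpoints $c$ and $G_n(c)$. The $n$-th pre-renormalization of $g$ at $c$ is the pair $(G_{n+1}|_{I_n},G_n|_{I_{n+1}})$. In this section we prove:

\begin{thm}\label{shadow}
Let $c$ be a non-degenerate critical point. There are $\kappa>0$ and an increasing $C^{1+\alpha}$ diffeomorphism $\Phi$, defined near $c$ and with $\Phi(c)=0$, such that for all large $n$,
\begin{equation}\label{conj}
|\Phi\circ G_n-A_n\circ\Phi|\le e^{-\kappa q_n}\quad\text{on }I_{n-1}.
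\end{equation}
\end{thm}

We place the origin at $c$. The words ``tame'' and ``negligible'' now refer to the scale $q_n$. Note that $q_{n+1}/q_n$ is bounded and bounded away from $1$, and that $|I_n|\ge e^{-o(q_n)}$ by Lemma~\ref{slow}.

\subsection{Smooth approximations of the return maps}

\begin{lem}\label{hn}
For large $n$ there is a function $h_n$, with tame $C^r$ norm on an $e^{-o(q_n)}$-neighborhood $U_n$ of $I_{n-1}$, such that $h_n-G_n$, $h_n'(0)$ and $h_n''(0)$ are negligible, and
\[
h_n'''(0)\ge e^{-o(q_n)},\qquad h_n'(x)\ge|x|^Ce^{-o(q_n)}-e^{-\kappa q_n}\quad\text{on }U_n,
\]
for some $\kappa>0$.
\end{lem}
\begin{proof}
Let $x\in I_{n-1}$ and $N=q_{n-1}$. For $-N<k<q_n$, $k\ne0$, the point $c_{-k}$ is not in $I_{n-1}$, and it is separated from $I_{n-1}$ by arcs of measure at least $1/(Cq_n)$. By Lemma~\ref{slow}, the intervals $(-N,0)$ and $(0,q_n)$ are regular for $x$. Proposition~\ref{smooth} gives an approximation $h_x^{N,q_n}-p_n$ of $G_n$ near $x$. After shrinking its domain we have $\Lambda_y(-N,q_n)\le\ell(y)+o(q_n)$ there. The lower bound for its derivative then follows from Theorem~\ref{growth} and \eqref{approx}.

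Patch these local approximations together by a partition of unity with tame $C^r$ norms. On overlaps they differ by a negligible amount in $C^0$, hence in $C^{r-1}$. So the lower bound is preserved. For the same reason $h_n$ and $h_c^{q_n,q_n}-p_n$ have negligibly close $3$-jets at $0$, which gives the remaining assertions.
\end{proof}

The maps $G_n$ commute and satisfy $G_{n+2}=G_{n+1}^{d_n}\circ G_n$. By interpolation,
\begin{equation}\label{relations}
h_{n+2}-h_{n+1}^{d_n}\circ h_n\ \text{ near }I_{n+1},\qquad h_n\circ h_{n+1}-h_{n+1}\circ h_n\ \text{ near }0
\end{equation}
are negligible in $C^{r-1}$. Here and below, ``near'' refers to a neighborhood of size $e^{-o(q_n)}$.

\subsection{Reversing renormalization}
For $0\le j<d_n$, the interval $G_{n+1}^j\circ G_n(I_{n+1})$ lies in $I_n$, at distance at least $|I_{n+2}|$ from $0$. By Lemma~\ref{hn}, $h_{n+1}^{d_n}$ is therefore a diffeomorphism near $G_n(I_{n+1})$, and its inverse has tame $C^r$ norm. Choose a cut-off function $\theta_n$ with tame $C^r$ norm which equals $1$ near $I_{n+1}$. Take its support so close to $I_{n+1}$ that this statement and \eqref{relations} apply there.

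Fix a large $n_0$, and let $L>n_0$. Set $f_L=h_L$ and $f_{L+1}=h_{L+1}$. For $n=L-1,\dots,n_0$, define a function on $U_n$ by
\[
f_n=h_n+\theta_n\cdot\big(f_{n+1}^{-d_n}\circ f_{n+2}-h_n\big).
\]
Let $E_n=\|f_n-h_n\|_{C^{r-1}}$. The functions $h_n$ have one more derivative than this norm requires, so there is no loss of smoothness. Thus, for some $\kappa>0$,
\[
E_n\le e^{o(q_n)}\big(E_{n+1}+E_{n+2}+e^{-\kappa q_n}\big),
\]
as long as $E_{n+1},E_{n+2}\le e^{-\kappa q_n/2}$. Since $q_{n+1}/q_n$ is bounded away from $1$, downward induction shows that the construction is well defined and that $E_n\le e^{-\kappa q_n/2}$. The choice of $n_0$ does not depend on $L$.

Let $L\to\infty$ along a diagonal subsequence. We obtain $C^{r-2}$ functions $f_n$, $n\ge n_0$, whose derivatives of order $r-2$ have tame Lipschitz constants. They are negligibly close to $h_n$ in $C^{r-2}$, and
\begin{equation}\label{exact}
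f_{n+2}=f_{n+1}^{d_n}\circ f_n\quad\text{near }I_{n+1}.
\end{equation}

\begin{lem}\label{pair}
For large $n$, the maps $f_{n+1}$ on $[0,f_n(0)]$ and $f_n$ on $[f_{n+1}(0),0]$ form a $C^{r-2}$ almost commuting pair $\zeta_n$. The pre-renormalization of $\zeta_n$ is $\zeta_{n+1}$, and its height is $d_n$.
\end{lem}
\begin{proof}
Let $\Delta_n=|f_n'(0)|+|f_n''(0)|$. It is negligible, and \eqref{exact} gives $\Delta_n\le e^{o(q_n)}\Delta_{n+2}$. Iterating, we find that $\Delta_n\le e^{o(q_L)}e^{-\kappa'q_L}$ for arbitrarily large $L$, with a fixed $\kappa'>0$. So $\Delta_n=0$. By Lemma~\ref{hn}, $f_n'''$ is positive near $0$, and $f_n'$ is positive on the rest of $U_n$. Thus the only critical point of $f_n$ is a cubic one at $0$.

In a neighborhood of $0$, \eqref{exact} gives
\[
f_{n+2}\circ f_{n+1}=f_{n+1}^{d_n}\circ(f_n\circ f_{n+1}),\qquad f_{n+1}\circ f_{n+2}=f_{n+1}^{d_n}\circ(f_{n+1}\circ f_n).
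\]
Let $\Delta_n'$ be the size of the $(r-2)$-jet of $f_n\circ f_{n+1}-f_{n+1}\circ f_n$ at $0$. Applying $f_{n+1}^{-d_n}$ shows that $\Delta_n'\le e^{o(q_n)}\Delta_{n+1}'$. By \eqref{relations}, $\Delta_n'$ is negligible. Hence it vanishes, as before.

The points which determine the height of $\zeta_n$ are negligibly close to the corresponding points of the orbit of $c$. The latter are $e^{-o(q_n)}$-separated, so they occur in the same order. The last assertion now follows from \eqref{exact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shadow}]
Fix a large $n_1$. Glue $\zeta_{n_1}$ and the pair $(A_{n_1+1},A_{n_1})$ into circle maps. By Lemma~\ref{pair} they have the same rotation number. Since $r\ge10$, each has the form $\psi^3+\mathrm{const}$ near its critical point, with $\psi$ a $C^3$ diffeomorphism. By Theorem~\ref{rigidity} they are $C^{1+\alpha}$-conjugate. Let $\Phi$ be the conjugacy, written in the original coordinates near the critical points. For large $n$ we have $\Phi\circ f_n=A_n\circ\Phi$ on the interval with endpoints $0$ and $f_{n-1}(0)$. This interval differs negligibly from $I_{n-1}$, and $f_n-G_n$ is negligible. This proves \eqref{conj}.
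\end{proof}

\section{Critical attractors at arbitrary dissipation}

We can now state and prove the main theorem.

\begin{thm}\label{main}
Let $b\in(0,1)$, let $\rho\in(0,1)$ be of bounded type, and let $r\ge10$. There is an open, dense and prevalent set $\cG\subset C^r(\TT)$ such that the following holds for every $V\in\cG$. Let $K\ge0$, and suppose that $F_{K,\mu}$ has an invariant graph $\Gamma$ with rotation number $\rho$. Then $\Gamma$ attracts a neighborhood at an exponential rate, the dynamics $g$ on $\Gamma$ is topologically conjugate to the rotation, and one of the following alternatives holds.
\begin{itemize}
\item[(I)] $\Gamma$ is a normally hyperbolic $C^r$ circle, and the conjugacy is a diffeomorphism.
\item[(II)] $\Gamma$ is Lipschitz but not $C^1$. It has a single critical orbit, which is non-degenerate, and it is universal in the following two senses.
\begin{itemize}
\item[(a)] There are a point $c$, a constant $\kappa>0$, and a local $C^{1+\alpha}$ diffeomorphism $\Phi$ with $\Phi(c)=0$, such that for all large $n$,
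\[
|\Phi\circ(g^{q_n}-p_n)-(A^{q_n}-p_n)\circ\Phi|\le e^{-\kappa q_n}\quad\text{on }I_{n-1}.
\]
In particular, the renormalizations of $g$ at $c$ and of $A$ at $0$ converge together exponentially fast in $C^0$.
\item[(b)] For every $\eps\in(0,1)$, all sufficiently small $t>0$, and every orbit $(x_n)$ of $F_{K,\mu\pm t}$ starting on $\Gamma$, all limit points of $x_n/n$ lie between $\rho(A\pm t^{1+\eps})$ and $\rho(A\pm t^{1-\eps})$.
\end{itemize}
\end{itemize}
The set $\cK$ of those $K\ge0$ for which such a graph exists is compact, and $K\in\cK$ determines $\mu$ and $\Gamma$. Alternative {\rm(I)} holds on an open subset of $[0,\infty)$ containing $0$. Thus {\rm(II)} holds at the first value $K_c$ at which the smooth circle is lost, and at every boundary point of $\cK$ in $(0,\infty)$.
\end{thm}

When the continued fraction of $\rho$ is periodic, (a) shows that the renormalizations of $g$ converge to the periodic orbit of renormalization studied in \cite{Ya,GY}.

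\begin{proof}
Take $\cG$ from Theorem~\ref{generic}. We saw in its proof that $\cK$ is bounded, and $\cK$ is closed by compactness. Uniqueness of $\mu$ and $\Gamma$ follows from Lemma~\ref{depend}(a).

\smallskip\noindent\emph{Graphs without critical points.}
By Theorem~\ref{growth} and Lemma~\ref{zero}, the singular values of $DF^n$ on $\Gamma$ are $e^{\pm o(n)}$ and $b^ne^{\pm o(n)}$. Hence there is a dominated splitting $E^c\oplus E^s$ with these rates \cite{BG}. A vector outside $E^c$ grows exponentially in backward time. On the other hand, $\int Dg^{-n}=1$ implies $Dg^{-n}(x)=O(n^2)$ for almost every $x$. So the Lipschitz graph $\Gamma$ is almost everywhere tangent to the continuous line field $E^c$, and it is therefore $C^1$. It is $r$-normally contracting, hence $C^r$, exponentially attracting and persistent \cite{HPS}. By Herman's theorem \cite{He}, the conjugacy to the rotation is a diffeomorphism. This is (I).

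By Lemma~\ref{depend}(a), the rotation number of the persisting graph crosses $\rho$ as $\mu$ varies. So for every nearby $K$ some $\mu$ gives a normally hyperbolic $\rho$-graph, and (I) is an open condition on $K$.

For the rest of the proof $\Gamma$ has a critical point $c$, which is non-degenerate. By Lemma~\ref{drop}, $\Gamma$ is not $C^1$. The estimate in (a) is Theorem~\ref{shadow}. It shows that $|I_n|$ is comparable to $|A_n(0)|$, and so decays exponentially in $n$. After rescaling $I_n$ to unit size, $\Phi$ is affine up to $O(|I_n|^\alpha)$. This gives the convergence of renormalizations.

\smallskip\noindent\emph{Attraction.}
Let a point be within $b^{N/4}$ of $x\in\Gamma$. Its orbit stays within $b^{N/4}e^{o(N)}$ of that of $x$ up to time $2N$. One of the intervals $(0,N)$, $(N,2N)$ is regular for $x$, and we apply the last assertion of Proposition~\ref{smooth} to it. For all large $N$ we obtain:
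\begin{equation}\label{attract}
F^{2N}\text{ maps the $b^{N/4}$-neighborhood of $\Gamma$ into its $b^{3N/4}$-neighborhood.}
\end{equation}
This implies exponential attraction.

\smallskip\noindent\emph{Absence of wandering intervals.}
The times $T_j$ at which the orbit of $c$ returns to $I_n\cup I_{n+1}$ are determined by $\rho$, so they are the same as for the critical orbit of $A$. By \eqref{conj}, the points $\Phi(c_{T_j})$ form a pseudo-orbit of the return map of $A$, with negligible errors. By Theorem~\ref{realbounds}, the errors remain negligible after conjugating $A$ to the rotation, where they merely add up. So for a small $\kappa'>0$ and all $T_j\le e^{\kappa'q_n}$, the point $\Phi(c_{T_j})$ is negligibly close to $A^{T_j}(0)$ modulo $1$. Using the H\"older property once more, we conclude that every arc in $I_n\cup I_{n+1}$ which misses the forward orbit of $c$ has negligible length.

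Since $|I_n|\to0$, the point $c$ belongs to the minimal set of $g$. Suppose that this set has a gap $J$. The iterates of $J$ miss the orbit of $c$. The first of them to meet the interior of $I_n\cup I_{n+1}$ is therefore contained in it, and occurs at a time $k\le q_{n+1}$. The earlier iterates are at distance at least $e^{-o(q_n)}$ from $c$. By Lemma~\ref{arcs}, $|g^k(J)|\ge e^{-o(q_n)}$, which is a contradiction for large $n$. Thus $g$ is minimal, and hence conjugate to the rotation.

\smallskip\noindent\emph{Dependence on the parameter.}
We treat the plus sign; the other case is symmetric. An orbit of $F_{K,\mu+t}$ satisfies
\[
x_{k+1}-g(x_k)=t+b\big(g^{-1}(x_k)-x_{k-1}\big).
\]
If it starts on $\Gamma$, then by induction the left side is at least $t$. Apply \eqref{attract} with $b^{N/4}$ comparable to $t^{1-\eps/4}$. Over $2N$ steps the perturbation moves points by at most $te^{o(N)}$. So the orbit stays within $t^{1-\eps/3}$ of $\Gamma$, and
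\[
g(x_k)+t\le x_{k+1}\le g(x_k)+t^{1-\eps/2}.
\]
Choose the least $n$ with $e^{-\kappa q_{n-1}}\le t^3$, so that $q_n$ is comparable to $\log(1/t)$. For $q\le q_{n+1}$ and $s=t^{1\pm\eps}$ we then have
\begin{equation}\label{push}
\begin{gathered}
g^q(x_k)+t\le x_{k+q}\le g^q(x_k)+t^{1-2\eps/3},\\
A^q+s\le(A+s)^q\le A^q+se^{o(q_n)} .
\end{gathered}
\end{equation}

Let $J_j$ be the interval with endpoints $0$ and $A_j(0)$, and let $Y=J_{n-2}\cup J_{n-1}$. Define $j(y)$ to be $n$ on $J_{n-1}$, $n+1$ on $J_n$, and $n-1$ on $J_{n-2}\setminus J_n$. Then $y\in J_{j(y)-1}$. The point $A_{j(y)}(y)$ lies in $Y$, at distance at least $e^{-o(q_n)}$ from $\partial Y$. So the sequence
\[
y_0=0,\qquad y_{i+1}=(A+s)^{q_{j(y_i)}}(y_i)-p_{j(y_i)}
\]
stays in $Y$. Let $T_i$ and $S_i$ be the sums of the first $i$ numbers $q_j$ and $p_j$ used. Then $S_i/T_i\to\rho(A+s)$.

Let $s=t^{1+\eps}$, and shift the orbit by an integer so that $x_0\ge c$. Suppose that $x_{T_i}-S_i\ge\Phi^{-1}(y_i)$, and put $j=j(y_i)$. By monotonicity of $g$, \eqref{push} and \eqref{conj},
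\[
x_{T_{i+1}}-S_{i+1}\ge G_j(\Phi^{-1}y_i)+t\ge\Phi^{-1}(A_jy_i)+t-t^2\ge\Phi^{-1}(y_{i+1}).
\]
By induction the inequality holds for all $i$, and so $\liminf x_k/k\ge\rho(A+t^{1+\eps})$. For $s=t^{1-\eps}$ and $x_0\le c$, the other two inequalities in \eqref{push} give $x_{T_i}-S_i\le\Phi^{-1}(y_i)$ in the same way. Hence $\limsup x_k/k\le\rho(A+t^{1-\eps})$.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{jets}}\label{app}

Fix $m$, an interval $[K_0,K_1]\subset(0,\infty)$, and $\kappa\in(0,\chi/20)$. Let $\eta=e^{-\kappa N}$, $w=2^{-j}$ and $\eps$ be as in Lemma~\ref{absorb}. Call $\omega$ \emph{bad} if for some $K\in[K_0,K_1]$ there is an $m$-isolated critical point $c$ with $\beta_N<\eta$. It suffices to show that the probabilities of these events are summable in $N$, since countably many choices of $m,K_0,K_1,\kappa$ are enough.

For such a point, put $H(\xi)=X_N(\xi,c_{-N})$ and $\xi_0=c_{-N+1}$. The first three derivatives of $h_c^{N,N}$ at $c$ are at most $e^{o(N)}\eta$ in absolute value, by the estimates at the beginning of \S\ref{sec:order}. By \eqref{defh},
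\begin{equation}\label{flat}
|H^{(k)}(\xi_0)|\le e^{o(N)}\eta,\qquad k=1,2,3 .
\end{equation}
Record intervals of length $\eta$ containing $K$ and $c_{-N}\bmod1$, and an index $i$ with $\dist(c,iw)\le w$. There are at most $C\eta^{-2}w^{-1}$ records.

Let $\omega,\tl\omega$ be bad with the same record, and suppose they differ only in the three coefficients with indices $(j,i,l)$. Let $\sigma$ be the largest of the three differences in absolute value, multiplied by $Kw^r$. Put $p=K(V_{\tl\omega}-V_\omega)$. This function is supported within $6w$ of $c$, and near $c$ it is a cubic polynomial. We have
\[
\|p\|_\infty\le Cw\sigma,\qquad\|p\|_{C^r}\le Cw,\qquad\max_{1\le k\le3}|p^{(k)}(c)|\ge\sigma/C .
\]

Let $H^*$ be defined like $H$, with the same initial data, but with $\vp+p$ in place of $\vp$. By Lemma~\ref{slow}, between times $-N$ and $N$ the relevant orbits meet the support of $p$ only at time $0$. Let $\Psi$ be the first coordinate of $F^{N-1}$. Near $\xi_0$,
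\[
H^*-H=(p\circ X_0)\cdot\Xi,\qquad\Xi=\int_0^1\partial_1\Psi\big(X_1+\theta\,p\circ X_0,\;X_0\big)\,d\theta .
\]
The $3$-jets of $\Xi$ and $X_0$ at $\xi_0$ are tame. Up to a negligible error, $\Xi(\xi_0)=P_c(0,N)$, and $\partial_\xi X_0=P_c(-N,0)$ at $\xi_0$. By Theorem~\ref{growth}, both are at least $e^{-o(N)}$. Solving for $p$ and differentiating three times, we get
\begin{equation}\label{direct}
\sigma\le e^{o(N)}\Big(w\sigma+\max_{1\le k\le3}\big|(H^*-H)^{(k)}(\xi_0)\big|\Big).
\end{equation}

Next we compare $H^*$ with the function $\tl H$ associated with $\tl\omega$. We have
\[
\tl\vp-(\vp+p)=(\tl K-K)V_{\tl\omega}+\tl\mu-\mu .
\]
By Lemma~\ref{depend}(a), $|\tl\mu-\mu|\le C(\eta+w\sigma)$. So the left side has $C^r$ norm at most $C(\eta+w\sigma)$. By Lemma~\ref{depend}(b), the initial points $(c_{-N+1},c_{-N})$ and $(\tl c_{-N+1},\tl c_{-N})$ are within $C(\eta+w\sigma)^{1-\eps}$ of each other on the cylinder. Therefore
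\[
\big|\tl H^{(k)}(\tl\xi_0)-(H^*)^{(k)}(\xi_0)\big|\le e^{o(N)}(\eta+w\sigma)^{1-\eps},\qquad k=1,2,3 .
\]
Combining this with \eqref{direct}, and with \eqref{flat} for both $H$ and $\tl H$, we obtain
\[
\sigma\le e^{o(N)}(\eta+w\sigma)^{1-\eps}.
\]
By Lemma~\ref{absorb}, the three coefficients of $\omega$ and $\tl\omega$ differ by at most $C\eta^{0.8}$. Each record thus has probability at most $C\eta^{2.4}$. The probability that $\omega$ is bad is at most $C\eta^{0.4}w^{-1}\le C\eta^{0.3}$, which is summable in $N$. \qed

\end{document}
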